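\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cL}{\mathcal L}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\cB}{\mathcal B}
\newcommand{\dH}{d_{\mathrm H}}
\newcommand{\dl}{d_{\log}}
\newcommand{\e}{\mathrm e}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{The Hausdorff dimension of the space of geodesic laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zhu and Bonahon conjectured that the space of geodesic laminations on a compact surface, with the metric $\dl$, has integer Hausdorff dimension, and that its Hausdorff measure vanishes in this dimension. We settle both conjectures. For an orientable surface of genus $g$ with $n$ boundary components, the dimension is $6g-6+2n$. For a non-orientable surface of Euler characteristic at most $-2$, it is never an integer. The measure vanishes whenever the space is uncountable. The main step identifies the dimension with the growth exponent of the number of simple closed geodesics.
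\end{abstract}

\maketitle

This article is concerned with the size of the space $\cL(S)$ of geodesic laminations on a compact connected surface $S$ of negative Euler characteristic. The surface may have boundary and need not be orientable. Give it a hyperbolic metric with geodesic boundary. A lamination $\lambda$ lifts to a closed subset $\widehat\lambda$ of the projective tangent bundle $PT(S)$, and $\dH(\lambda,\lambda')$ denotes the Hausdorff distance between such lifts. Zhu and Bonahon \cite{ZB} introduced the metric
\[
\dl(\lambda,\lambda')=\frac1{\left|\log\min\{\dH(\lambda,\lambda'),\frac14\}\right|},
\]
whose Lipschitz class depends only on the topology of $S$. All dimensions and measures below refer to $\dl$.

The 3--times-punctured sphere, the twice-punctured projective plane and the once-punctured Klein bottle have only countably many laminations \cite{BZ}. \emph{We exclude these three surfaces throughout.} For the once-punctured torus and the 4--times-punctured sphere, Bonahon and Zhu \cite{BZ} proved that the subspace $\cL_0(S)$ of laminations disjoint from the boundary has Hausdorff dimension $2$ and $2$--dimensional measure $0$. For other surfaces, it is shown in \cite{ZB} that the Hausdorff dimension $\delta$ of $\cL(S)$ is finite and at least $2$. It is conjectured there that $\delta$ is always an integer, and that the $\delta$--dimensional measure always vanishes. We know of no later progress on these questions.

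Let $n$ be the number of boundary components of $S$, and let
\[
D=-3\chi(S)-n
\]
be the dimension of the space $\ML(S)$ of measured laminations in the interior of $S$. Our first two results decide the first conjecture.

\begin{theorem}\label{thm:or}
If $S$ is orientable of genus $g$, then $\cL(S)$ and $\cL_0(S)$ have Hausdorff dimension $\delta=D=6g-6+2n$.
\end{theorem}

\begin{theorem}\label{thm:nonor}
If $S$ is non-orientable and $\chi(S)\le-2$, then $\cL(S)$ and $\cL_0(S)$ have the same Hausdorff dimension $\delta$, and
\[
D-1<\delta<D.
\]
In the remaining case of the closed non-orientable surface $N_3$ of genus $3$, both spaces have dimension $\delta=D-1=2$.
\end{theorem}

The second conjecture holds without exception.

\begin{theorem}\label{thm:meas}
The $\delta$--dimensional Hausdorff measure of $\cL(S)$ is equal to $0$.
\end{theorem}

The proofs in \cite{BZ} rest on the classification of curves by their slopes. We replace it by the following result. Let $s(L)$ be the number of simple closed geodesics of length at most $L$ in the interior of $S$.

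\begin{theorem}\label{thm:growth}
The Hausdorff and box dimensions of $\cL(S)$ and of $\cL_0(S)$ are all equal to
\[
\delta=\lim_{L\to\infty}\frac{\log s(L)}{\log L},
\]
and $s(L)=O(L^\delta)$. If $S\ne N_3$, the same limit is obtained by counting only the mapping class group orbit of any one of these geodesics.
\end{theorem}

The existence of the limit is part of the statement. For orientable surfaces it is well known, and Mirzakhani \cite{Mir} proved that $s(L)/L^D$ has a positive limit. For non-orientable surfaces, Gendulphe \cite{Gen} proved that $s(L)=o(L^D)$ and conjectured a power law. Khan \cite{Kha} obtained purely exponential orbit growth for closed non-orientable surfaces in a modified Teichm\"uller metric, and asked whether curves are counted by an exponent smaller than $D$. Theorems~\ref{thm:nonor} and \ref{thm:growth} provide such an exponent, although not an asymptotic formula. For the 3--times-punctured projective plane, the exponent is known to be Baragar's constant \cite{Bar,HN,Mag}, so that $2.430<\delta<2.477$ in that case. A related loss of dimension, for interval exchanges with flips in the Euclidean metric, is due to Skripchenko and Troubetzkoy \cite{ST}.

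Several ideas are borrowed. The covering argument of Section~\ref{s:tracks} uses Rauzy graphs \cite{Rau} in the role that zippers play in \cite{ZB}. The lower bound of Section~\ref{s:dim} follows the semigroup method of Bishop and Jones \cite{BJ}, and Lemma~\ref{l:bal} is in the spirit of the extension lemma of Yang \cite{Yang}. In Section~\ref{s:meas}, Dehn twists play the part of the large partial quotients of \cite{BZ} and of the cusps of Sullivan \cite{Sul}. Section~\ref{s:nonor} adapts the divergence argument of Dal'bo, Otal and Peign\'e \cite{DOP} and the self-improvement argument of Gehring \cite{Geh}.

\section{Curves and mapping classes}\label{s:curves}

The letter $C$ denotes a positive constant which may change from one occurrence to the next. It depends only on $S$ and on auxiliary objects that have been fixed. We write $a\asymp b$ when $a\le Cb$ and $b\le Ca$. The scales $L$ and $r$ are at least $1$. For background on laminations, see \cite{CEG,FLP,PH}, and \cite{Hat,Gen} for the non-orientable case.

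A \emph{curve} is a simple closed geodesic in the interior of $S$. An \emph{integral multicurve} is a finite, possibly empty, sum of disjoint curves with positive integer weights. Length is denoted by $\ell$. Integral multicurves are the lattice points of the piecewise linear space $\ML(S)$, and consequently
\begin{equation}\label{e:lattice}
\#\{\text{integral multicurves of length}\le L\}\asymp L^D.
\end{equation}
This holds for every compact hyperbolic surface with geodesic boundary. The intersection number $i$ counts transverse intersections of geodesics, so that $i(\alpha,\alpha)=0$ even for a one-sided curve $\alpha$. It extends continuously to measured laminations.

Let $\Gamma$ be the group of isotopy classes of homeomorphisms of $S$, where isotopies may rotate the boundary. The surface $N_3$ contains a unique curve with orientable complement \cite{Sch,Gen}. When $S=N_3$, let $S_0$ be the once-punctured torus obtained by cutting along this curve. In all other cases, set $S_0=S$. The group $\Gamma$ acts on $\ML(S_0)$. Two elements $\mu$, $\mu'$ of $\ML(S_0)$ \emph{fill} if $i(\xi,\mu)+i(\xi,\mu')>0$ for every non-zero $\xi\in\ML(S_0)$. This is an open condition.

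\begin{lemma}\label{l:fill}
For every non-zero $\mu\in\ML(S_0)$ and every curve $\alpha$ of $S_0$, there exists $f\in\Gamma$ such that $\mu$ and $f\alpha$ fill.
\end{lemma}

\begin{proof}
Suppose that $S_0$ is orientable. There are two pseudo-Anosov classes of $S_0$ with different attracting laminations. Let $\psi$ be one whose attracting lamination $\mu^+$ is not proportional to $\mu$. Only the multiples of $\mu^+$ have zero intersection with $\mu^+$, so $\mu$ and $\mu^+$ fill. Since $\psi^k\alpha$ converges projectively to $\mu^+$, we can take $f=\psi^k$ with $k$ large.

Otherwise $S_0=S$ and $\chi(S)\le-2$. The same argument applies in the orientation cover, once we find two such pseudo-Anosov classes among the orientation-preserving lifts of elements of $\Gamma$. By Ivanov's classification \cite{Iva}, a subgroup has two such elements if it contains a non-trivial multitwist and preserves no non-empty family of disjoint curves. The Dehn twists of $S$ lift to multitwists. A curve in an invariant family would therefore project to a closed geodesic $\eta$ crossing no two-sided curve of $S$.

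Choose a family of disjoint one-sided curves cutting $S$ into a sphere with $2-\chi(S)\ge4$ holes. This sphere is filled by curves that are two-sided in $S$, so $\eta$ belongs to the family. Now $\eta$ lies in a twice-punctured projective plane disjoint from the rest of the family, and this subsurface contains a second one-sided curve. Substituting it for $\eta$ gives a family of the same kind which does not contain $\eta$, a contradiction.
\end{proof}

Fix a two-sided curve $c$ of $S_0$, and a curve $c'=f_0c$ with $f_0\in\Gamma$ such that $c$ and $c'$ fill. Set
\[
|\mu|=i(\mu,c)+i(\mu,c'),\qquad \|\ph\|=|\ph c|+|\ph c'|,
\]
and let $M(L)$ be the number of $\ph\in\Gamma$ with $\|\ph\|\le L$. This number is finite, and $\|\ph^{-1}\|=\|\ph\|\ge1$.

Let $\beta$ be a curve, or a simple geodesic arc orthogonal to $\partial S$ at both ends. The components of $S-(c\cup c')$ are discs, annuli along $\partial S$ and, for $N_3$, one M\"obius band. In each of them a simple arc can be homotoped to bounded length, its ends being fixed on $c\cup c'$ and free on $\partial S$. Hence $\ell(\beta)\le C(|\beta|+1)$. We also have the usual bound $i(\beta,\beta')\le C\ell(\beta)\ell(\beta')$. It follows that $|\beta|\asymp\ell(\beta)$ for the curves of $S_0$. Since $|\ph\beta|=i(\beta,\ph^{-1}c)+i(\beta,\ph^{-1}c')$, we also obtain
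\begin{equation}\label{e:norm}
\ell(\ph\beta)\le C\|\ph\|\,\ell(\beta),\qquad \|\ph\psi\|\le C\|\ph\|\,\|\psi\|.
\end{equation}

\begin{lemma}\label{l:graph}
Fix an integer $k$. Let $G\subset S$ be a piecewise geodesic graph, with no component contained in a disc, such that $G\cup\partial S$ has at most $k$ vertices and edges. Then $G=\ph(G_0)$, where $G_0$ belongs to a finite list of graphs depending only on $k$, and where $\ph$ is a homeomorphism with $\|\ph\|\le C\ell(G)$.
\end{lemma}

\begin{proof}
Add to $G$ the edges of a fixed geodesic triangulation of $S$. The faces of the resulting graph are open discs. Delete, one at a time, edges outside of $G\cup\partial S$ which have a free end or which separate two distinct faces. The faces remain discs. We end with a graph $H$ of length at most $C\ell(G)$, with exactly one face in each component of $S-(G\cup\partial S)$, and with no free end outside of $G$.

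The Euler characteristic of $H$ is therefore bounded. After erasing the bivalent vertices that are not vertices of $G\cup\partial S$, the graph $H$ has boundedly many vertices and edges. Thus $(H,G)=\ph(H_0,G_0)$ for one of finitely many pairs $(H_0,G_0)$. The curves $c$ and $c'$ are homotopic to fixed edge paths in $H_0$, so $\ph c$ and $\ph c'$ have length at most $C\ell(H)$.
\end{proof}

The next lemma shows that every mapping class is close to one which stretches all curves disjoint from a given curve at a comparable rate.

\begin{lemma}\label{l:bal}
Let $\alpha$ be a curve of $S_0$. There exists $\eps>0$ such that the set $\cB_\alpha$ of those $\ph\in\Gamma$ for which
\begin{equation}\label{e:bal}
i(\mu,\alpha)+\frac{|\ph\mu|}{\|\ph\|}\ge\eps|\mu|\qquad\text{for every }\mu\in\ML(S_0)
\end{equation}
has the following properties.
\begin{enumerate}
\item[(i)] There is a finite set $F\subset\Gamma$ such that $\Gamma=\cB_\alpha F^{-1}$.
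\item[(ii)] On $\cB_\alpha$ we have $\ell(\ph\alpha)\asymp\|\ph\|$, and the map $\ph\mapsto\ph\alpha$ is at most $C$--to--one.
\end{enumerate}
\end{lemma}

\begin{proof}
The set of $\xi\in\ML(S_0)$ with $|\xi|=1$ is compact. By Lemma~\ref{l:fill}, there are a finite set $F$ and $\eps_0>0$ such that each of these $\xi$ satisfies, for some $f\in F$,
\[
i(\mu,f\alpha)+i(\mu,\xi)\ge\eps_0|\mu|\qquad\text{for every }\mu.
\]
Given $\psi\in\Gamma$, one of the curves $\psi^{-1}c$, $\psi^{-1}c'$, call it $\beta$, has $|\beta|\ge\|\psi\|/2$. For $\xi=\beta/|\beta|$ we then have $i(\mu,\xi)\le2|\psi\mu|/\|\psi\|$. Take the corresponding $f$ and replace $\mu$ by $f\mu$. This gives
\[
i(\mu,\alpha)+2|\psi f\mu|/\|\psi\|\ge\eps_0|f\mu|.
\]
Since $|f\mu|\asymp|\mu|$ and $\|\psi f\|\asymp\|\psi\|$, the element $\psi f$ satisfies \eqref{e:bal} for a uniform $\eps$. This proves (i).

Taking $\mu=\alpha$ in \eqref{e:bal} and using \eqref{e:norm} shows that $\ell(\ph\alpha)\asymp\|\ph\|$. Suppose that $\ph,\ph'\in\cB_\alpha$ and $\ph\alpha=\ph'\alpha$. Then $\|\ph\|\asymp\|\ph'\|$, and $\psi=\ph^{-1}\ph'$ fixes $\alpha$. Applying \eqref{e:bal} to $\psi c$ gives $\eps|\psi c|\le i(c,\alpha)+|\ph'c|/\|\ph\|\le C$, and similarly for $c'$. So $\psi$ belongs to a fixed finite set.
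\end{proof}

Let $s_\alpha(L)$ count the curves of length at most $L$ in the orbit $\Gamma\alpha$. Let $Z_K(L)$ count the integral multicurves of length at most $L$ whose one-sided components have weight at most $K$.

\begin{proposition}\label{p:count}
For a fixed curve $\alpha$ of $S_0$ and a fixed $K\ge1$,
\[
s(L)\le Z_K(L)\le CM(CL)\qquad\text{and}\qquad M(L)\le Cs_\alpha(CL).
\]
\end{proposition}

\begin{proof}
The first inequality is clear, and the last one follows from Lemma~\ref{l:bal}.

For each family of disjoint curves $\gamma_j$, choose once and for all a model family $(\gamma_j^0)$ and an element $\ph$ as in Lemma~\ref{l:graph}, with $\ph\gamma_j^0=\gamma_j$ and $\|\ph\|\le C\sum\ell(\gamma_j)$. To the multicurve $\sum k_j\gamma_j$ associate $\psi=\ph\prod T_j^{k_j}$, where $T_j$ is a Dehn twist along $\gamma_j^0$ and where the product runs over the two-sided components. Then
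\[
\ell(\psi c)\le\ell(\ph c)+\sum k_j\,i(c,\gamma^0_j)\,\ell(\gamma_j)\le CL,
\]
and similarly for $c'$. Hence $\|\psi\|\le CL$. The model and $\psi$ determine the curves $\gamma_j=\psi\gamma_j^0$, and therefore $\ph$. They then determine the weights of the two-sided components, because the $T_j$ form a basis of a free abelian group. There are boundedly many choices for the model and for the other weights.
\end{proof}

\section{Distance estimates}\label{s:dist}

Let $\overline S$ be the double of $S$ along its boundary, or $S$ itself if it is closed. We identify its universal cover with the upper half-plane $\mathbb H^2$. A mapping class of $S$ extends to $\overline S$ by symmetry, and each of its lifts induces a homeomorphism $h$ of the circle at infinity.

\begin{lemma}\label{l:qs}
Let $h$ be induced by $\ph\in\Gamma$. Compose it on both sides with isometries so that it becomes an increasing homeomorphism of $\mathbb R$ fixing $0$. Then, for all non-zero $x,y\in\mathbb R$,
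\[
\bigl|\log|h(x)/h(y)|\bigr|\le C\|\ph\|\left(1+\bigl|\log|x/y|\bigr|\right).
\]
\end{lemma}

\begin{proof}
We use the Liouville measure $dx\,dy/(x-y)^2$ on the space of geodesics of $\mathbb H^2$; see \cite{Bon}. The geodesics crossing a given segment have measure proportional to its length. A \emph{box} is the set of geodesics joining two disjoint closed intervals of the circle. We claim that every box $Q$ of measure $\log2$ has an image $h(Q)$ of measure at most $C\|\ph\|$.

Choose finitely many curves and orthogonal arcs cutting $S$ into discs. Together with $\partial S$, they give closed geodesics $a_j$ in $\overline S$ such that every geodesic of $\mathbb H^2$ crosses a lift of some $a_j$. By \eqref{e:norm}, $\ell(\ph a_j)\le C\|\ph\|$. All boxes of measure $\log 2$ are isometric. After applying a covering transformation, we may therefore assume that $Q$ lies in a fixed compact set of geodesics. Cover this compact set by finitely many sets, each consisting of the geodesics that cross a lift $\widetilde a$ of some $a_j$ in a given segment shorter than $a_j$. The image under $h$ of such a set consists of geodesics crossing $h(\widetilde a)$, and is disjoint from its translates under the stabilizer of $h(\widetilde a)$. Its measure is thus at most $C\ell(\ph a_j)$. This proves the claim.

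For $x>0$, the boxes $[x,2x]\times[-\infty,0]$ and $[x,\infty]\times[-x,0]$ have measure $\log2$. Their images have measures
\[
\log\frac{h(2x)}{h(x)}\qquad\text{and}\qquad\log\Bigl(1+\frac{|h(-x)|}{h(x)}\Bigr).
\]
These are bounded by $C\|\ph\|$, and the same holds with the two half-lines exchanged. The lemma follows by monotonicity.
\end{proof}

We will use the following elementary description of proximity. Up to a bounded additive change of $R\ge0$, the lift of a geodesic to $PT(\mathbb H^2)$ passes within $\e^{-R}$ of the vertical line at $\sqrt{-1}$ exactly when its end points $x,y$ can be ordered so that $|x|\le\e^{-R}$ and $|y|\ge\e^R$.

\begin{proposition}\label{p:lip}
Every $\ph\in\Gamma$ acts on $(\cL(S),\dl)$ by a $C\|\ph\|$--Lipschitz map.
\end{proposition}

\begin{proof}
Let $\dH(\lambda,\lambda')=\e^{-R}$. Since $\dl$ is bounded, we may assume that $R/\|\ph\|$ is large. Take a point on a leaf of $\ph\lambda$ and lift it to $\mathbb H^2$. Normalize $h$ so that this leaf and the corresponding leaf of $\lambda$ both join $0$ to $\infty$, so that the point is $\sqrt{-1}$, and so that $h(1)=1$. Some leaf of $\lambda'$ has end points with $|x|\le\e^{C-R}$ and $|y|\ge\e^{R-C}$.

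By Lemma~\ref{l:qs} applied to $h^{-1}$, the four points $z=h^{-1}(\pm\e^{\pm R'})$ satisfy $\bigl|\log|z|\bigr|\le C\|\ph\|(1+R')$. By monotonicity, $|h(x)|\le\e^{-R'}$ and $|h(y)|\ge\e^{R'}$ for some $R'\ge R/(C\|\ph\|)$. Together with the symmetric statement, this gives $\dH(\ph\lambda,\ph\lambda')\le C\e^{-R'}$, as required.
\end{proof}

Let $\gamma$ be a two-sided curve, with an orientation of an annular neighborhood, and let a geodesic cross $\gamma$. Lift the crossing to $\mathbb H^2$, with coordinates respecting this orientation, so that $\gamma$ joins $0$ to $\infty$ and the other geodesic has end points $x<0<y$. The \emph{twisting} of the crossing is
\[
t=\log(y/|x|).
\]
It does not depend on the coordinates. The acute crossing angle $\theta$ satisfies $\tan(\theta/2)=\e^{-|t|/2}$. Fix an orientation near $c$, and let $T$ be the Dehn twist along $c$, with the sign for which (ii) below holds.

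\begin{lemma}\label{l:twist}
Consider a crossing of twisting $t$ between a lamination $\lambda$ and the curve $c$.
\begin{enumerate}
\item[(i)] The corresponding crossing of $\ph\lambda$ with $\ph c$, for the orientation transported by $\ph$, has twisting within $C\|\ph\|$ of $t\,\ell(\ph c)/\ell(c)$.
\item[(ii)] The corresponding crossing of $T^k\lambda$ with $c$ has twisting within $2\ell(c)$ of $t+k\ell(c)$.
\end{enumerate}
In addition, for an arbitrary two-sided curve $\gamma$:
\begin{enumerate}
\item[(iii)] If $\lambda$ crosses $\gamma$ with twisting $t$, every point of $\widehat\gamma$ is within $C\e^{-(|t|-\ell(\gamma))/2}$ of $\widehat\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), normalize $h$ so that it fixes $0$, $1$ and $\infty$. Then $h(\e^{\ell(c)}x)=\e^{\ell(\ph c)}h(x)$. So $\log|h(x)|$ is within $\ell(\ph c)$ of $\frac{\ell(\ph c)}{\ell(c)}\log|x|$ when $x>0$, and within $\ell(\ph c)+\bigl|\log|h(-1)|\bigr|$ of it when $x<0$. Both errors are at most $C\|\ph\|$, by \eqref{e:norm} and Lemma~\ref{l:qs}.

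For (ii), lift $T^k$ so that it is the identity on the region adjacent to the lift of $c$ on the negative side. Then $h$ commutes with $x\mapsto\e^{\ell(c)}x$, fixes a negative number, and multiplies some positive number by $\e^{k\ell(c)}$. The estimate follows by monotonicity.

For (iii), translate the leaf along the lift of $\gamma$ until the crossing is within $\ell(\gamma)/2$ of the given point, and use the above description of proximity.
\end{proof}

\section{Train tracks and coverings}\label{s:tracks}

Let $\cov(r)$ be the least number of sets of $\dl$--diameter at most $1/r$ that cover $\cL(S)$. In this section we bound $\cov(r)$ by approximating each lamination by a train track of length $O(r)$.

The union of all laminations of $S$ is compact, and it is nowhere dense in $\overline S$ by the theorem of Birman and Series \cite{BS}. Fix a geodesic triangulation $\Delta$ of $\overline S$ whose vertices avoid this union. By compactness, all leaves stay at a definite distance from the vertices and cross the edges of $\Delta$ at definite angles. A \emph{word} of $\lambda$ is a finite sequence of co-oriented edges of $\Delta$ that are crossed consecutively by an oriented leaf of $\lambda$.

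Let $r$ be a large integer. Two points of $\lambda$ on an edge $e$ of $\Delta$ are \emph{equivalent} if their leaves cross the same $r$ edges before $e$ and the same $r$ edges after $e$. Choose one point in each equivalence class. For each arc of $\lambda$ crossing a triangle, join the points chosen in the classes of its two ends by a geodesic segment in this triangle. This defines a graph $G_r(\lambda)$. Up to reversal, its vertices correspond to the words of length $2r+1$ and its edges to the words of length $2r+2$. A \emph{train path} is an edge path of $G_r(\lambda)$ which passes to the other side of the edge of $\Delta$ at each vertex. A path \emph{tracks} a geodesic if they have lifts at bounded distance from each other.

\begin{lemma}\label{l:track}
For $r$ large, independently of $\lambda$, the graph $G=G_r(\lambda)$ has the following properties.
\begin{enumerate}
\item[(i)] It is embedded in $S$ and has at most $Cr$ edges. After erasing bivalent vertices, it satisfies the hypotheses of Lemma~\ref{l:graph} for a fixed $k$.
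\item[(ii)] Every leaf of $\lambda$ is tracked by a train path.
\item[(iii)] Every bi-infinite train path tracks a geodesic whose lift to $PT(S)$ lies within $C\e^{-r/C}$ of $\widehat\lambda$. The successive words of length $2r+2$ of this geodesic are those that label the edges of the path.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (ii) holds by construction. Leaves through equivalent points stay at bounded distance over a length $r/C$ in both directions, so their tangent lines at these points are $C\e^{-r/C}$--close. A train path is therefore a broken geodesic whose segments have length at least $1/C$ and are $C\e^{-r/C}$--close to arcs of $\lambda$, and whose exterior angles are at most $C\e^{-r/C}$. Such a broken geodesic is $C\e^{-r/C}$--close, in the projective tangent bundle, to a geodesic. For $r$ large, the two cross the same edges of $\Delta$. Consecutive labels along the path are shifts of each other, and (iii) follows.

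If two leaves cross the same successive edges, so does every leaf between them. The equivalence classes are therefore convex in the ordered set $\lambda\cap e$. If two segments of $G$ crossed, the corresponding arcs of $\lambda$ would cross as well. So $G$ is embedded. It is contained in $S$ because $\partial S$ is geodesic, and it meets $\partial S$ in boundedly many vertices and segments.

Let $p(j)$ be the number of words of length $j$. Those ending with a given co-oriented edge $e$ divide $\lambda\cap e$ into convex subsets. The choice of the next edge divides $\lambda\cap e$ into at most two convex subsets. Hence at most one word of length $j$ ending with $e$ has two continuations, and $p(j+1)-p(j)\le C$. It follows that $G$ has at most $Cr$ edges and that $-\chi(G)=\frac12\bigl(p(2r+2)-p(2r+1)\bigr)\le C$. Every vertex has valence at least $2$. Each component of $G$ carries a component of $\lambda$, so there are boundedly many of them and none lies in a disc. This proves (i).
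\end{proof}

\begin{proposition}\label{p:cov}
We have $\cov(r)\le CM(Cr)$.
\end{proposition}

\begin{proof}
Erase the bivalent vertices of $G_r(\lambda)$, and record at each remaining vertex the partition of the edge ends into two sides. By Lemmas~\ref{l:graph} and \ref{l:track}(i), these data fall into at most $CM(Cr)$ isotopy classes. Suppose that $\lambda$ and $\lambda'$ give the same class. A leaf of $\lambda'$ is tracked by a train path of $G_r(\lambda')$, and therefore by a train path of $G_r(\lambda)$. By Lemma~\ref{l:track}(iii), its lift lies within $C\e^{-r/C}$ of $\widehat\lambda$. By symmetry, $\dl(\lambda,\lambda')\le C/r$. It remains to multiply $r$ by a constant.
\end{proof}

\section{The Hausdorff dimension of $\cL(S)$}\label{s:dim}

Let $X\subset\cL_0(S)$ be the closure of the orbit $\Gamma c$. It is compact and $\Gamma$--invariant, and its elements lie in the interior of $S_0$. In this section, $\delta$ denotes the Hausdorff dimension of $X$, which will turn out to be that of $\cL(S)$. It is finite by \eqref{e:lattice} and Propositions~\ref{p:count} and \ref{p:cov}.

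\begin{proposition}\label{p:lower}
We have $\delta>0$ and $s_c(L)\le CL^\delta$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:graph}, each $\gamma\in\Gamma c$ can be written as $\gamma=\ph_\gamma c$ with $\|\ph_\gamma\|\le C\ell(\gamma)$. Let $V$ be the open subset of $X$ consisting of the laminations that cross $c$ somewhere with twisting greater than $t_1$. By Lemma~\ref{l:twist}(i), we can fix $t_1$ so large that every $\lambda\in\ph_\gamma V$ crosses $\gamma$ with twisting at least $12\ell(\gamma)$. By Lemma~\ref{l:twist}(iii),
\begin{equation}\label{e:near}
\widehat\gamma\text{ lies within }C\e^{-5\ell(\gamma)}\text{ of }\widehat\lambda\qquad\text{for every }\lambda\in\ph_\gamma V.
\end{equation}

We first show that, if $L$ is large and if $\gamma,\gamma'\in\Gamma c$ have lengths in $[L,2L]$ and cross each other, then $\ph_\gamma V$ and $\ph_{\gamma'}V$ are disjoint. Let $\theta$ be the angle at a crossing, let $p$ be a lift of this crossing, and let $a$, $b$ be the covering translations along the two geodesics through $p$. They do not commute, so $ab(p)$ and $ba(p)$ are at distance at least $1/C$. On the other hand, $b$ is conjugate to a translation along the axis of $a$ by a rotation of angle $\theta$ around $p$, so this distance is at most $C\theta\e^{\ell(\gamma)+\ell(\gamma')}$. Hence $\theta\ge\e^{-4L}/C$. Now, two disjoint geodesics passing within $\rho$ of each other have tangent lines within $C\rho$ there. If a lamination belonged to both sets, \eqref{e:near} would thus give $\theta\le C\e^{-5L}$, a contradiction.

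We next select a set of curves for which $\ph_\gamma$ maps $V$ well inside itself. Every $\lambda\in X$ crosses $c$ or $c'=f_0c$. By compactness, there exists $t_0$ such that, for every $\lambda\in X$, one of $\lambda$ and $f_0^{-1}\lambda$ crosses $c$ with twisting in $[-t_0,t_0]$. By Lemma~\ref{l:twist}(ii), a fixed power of $T$ turns this crossing into one whose twisting lies in a fixed interval $[t_1+2,t_2]$. Let $\mathcal G$ be the set of curves of $\Gamma c$ that cross $c$ somewhere with twisting in this interval. Then
\begin{equation}\label{e:G}
s_c(L)\le2\,\#\{\gamma\in\mathcal G;\ \ell(\gamma)\le CL\}.
\end{equation}
Let $U\subset V$ be the non-empty compact set of those $\lambda\in X$ that cross $c$ somewhere with twisting in $[t_1+1,t_2+1]$. By \eqref{e:near}, $\ph_\gamma V\subset U$ for every sufficiently long $\gamma\in\mathcal G$.

Take $L$ large, and let $A$ be the set of those $\ph_\gamma$ with $\gamma\in\mathcal G$ and $L\le\ell(\gamma)\le2L$. Assume that it is non-empty. Let $m_0$ be the maximal number of disjoint curves in $S$. We have shown that a lamination belongs to $\ph V$ for at most $m_0$ elements $\ph\in A$. Since $\ph V\subset V$, it belongs to $\omega_1\cdots\omega_kV$ for at most $m_0^k$ sequences $(\omega_1,\dots,\omega_k)\in A^k$. By Proposition~\ref{p:lip}, the inverses of the elements of $A$ are $C_1L$--Lipschitz for a fixed $C_1$.

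For each $\omega\in A^{\mathbb N}$, choose $\lambda_\omega$ in the intersection of the nested compact sets $\omega_1\cdots\omega_kU$. Let $\rho>0$ be the distance from $U$ to $X-V$. If a set $Y\subset X$ of diameter less than $\rho(C_1L)^{-k}$ contains $\lambda_\omega$, then $Y\subset\omega_1\cdots\omega_kV$. Consequently, for the uniform product measure on $A^{\mathbb N}$, the set of $\omega$ with $\lambda_\omega\in Y$ has outer measure at most $(m_0/\#A)^k$.

Suppose that $\#A\ge m_0(C_1L)^\sigma$ for some $\sigma>0$. Taking $k$ as large as possible, we see that this outer measure is at most $(C_1L\diam Y/\rho)^\sigma$ for every small set $Y$. Summing over a covering of $X$ shows that $X$ has positive $\sigma$--dimensional measure, so that $\sigma\le\delta$. Therefore
\[
\#A\le m_0(C_1L)^\delta.
\]
If $\delta$ were $0$, this and \eqref{e:G} would give $s_c(L)=O(\log L)$. This is impossible, since the curves $T^kc'$ are distinct and have length at most $Ck$ for $k\ge1$. So $\delta>0$, and summing over dyadic intervals of lengths concludes the proof.
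\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Let $\alpha$ be a curve of $S_0$. By Proposition~\ref{p:count}, each of the functions $M$, $s$, $s_\alpha$ and $s_c$ is bounded by each of the others, up to multiplying its value and its argument by constants. Propositions~\ref{p:cov} and \ref{p:lower} then give
\begin{equation}\label{e:upper}
\cov(L)\le CM(CL),\qquad M(L)\le CL^\delta,\qquad s(L)\le CL^\delta.
\end{equation}
Thus the upper box dimension of $\cL(S)$ is at most $\delta$. Since $X\subset\cL_0(S)\subset\cL(S)$, the Hausdorff and box dimensions of these three spaces are all equal to $\delta$. In particular $\log\cov(L)/\log L$ tends to $\delta$. By \eqref{e:upper}, the same holds for $M$, and hence for $s$ and $s_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:or}]
An orientable surface has no one-sided curve, so $Z_1(L)\asymp L^D$ by \eqref{e:lattice}. Proposition~\ref{p:count} and \eqref{e:upper} give $\delta\ge D$. The bound $s(L)\le Z_1(L)$ gives $\delta\le D$.
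\end{proof}

\section{The Hausdorff measure of $\cL(S)$}\label{s:meas}

This section is devoted to the proof of Theorem~\ref{thm:meas}. Let $\nu$ be the $\delta$--dimensional Hausdorff measure on $\cL(S)$. It is finite by \eqref{e:upper}. By Proposition~\ref{p:lip} applied to $\ph^{-1}$,
\begin{equation}\label{e:conf}
\nu(\ph Y)\ge(C\|\ph\|)^{-\delta}\nu(Y)
\end{equation}
for every $\ph\in\Gamma$ and $Y\subset\cL(S)$. We assume that $\nu\ne0$ and seek a contradiction. The idea is that repeated Dehn twists pack too much measure into a small set.

Recall that a lamination consists of finitely many minimal sublaminations and of finitely many isolated leaves spiralling along them \cite[Theorem~4.2.8]{CEG}. There are only countably many laminations whose minimal sublaminations are all closed geodesics, and they form a null set. Every other lamination has an image $\lambda$ under $\Gamma$ such that $c$ crosses all the non-closed minimal sublaminations of $\lambda$. This follows from Lemma~\ref{l:fill} when $S\ne N_3$. When $S=N_3$ there is only one such sublamination, since each fills a subsurface of negative Euler characteristic, and it must cross $c$ or $c'$.

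For such a $\lambda$, cut the lifts of its leaves along the lifts of $c$. Each end of a resulting \emph{piece} either lies on a lift of $c$, or tends to an end point of a lift of a closed geodesic. The \emph{type} of the piece is the pair consisting of these two lifts or points at infinity. The \emph{pattern} of $\lambda$ relative to $c$ is the set of the types of its pieces. It consists of finitely many orbits of the covering group. Indeed, the compact pieces project to disjoint arcs, and the others lie in closed or isolated leaves. There are therefore countably many patterns. Note that $T$ does not change the pattern.

By \eqref{e:conf} and countable subadditivity, there is a set $E_0$ of positive outer measure consisting of laminations as above, all with the same pattern, and all of whose crossings with $c$ have twisting in a fixed interval $[-t_0,t_0]$. The laminations in the closure of $E_0$ still cross $c$, with the same bound on the twisting.

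Because $\nu$ is a finite Hausdorff measure, its upper $\delta$--dimensional density is finite almost everywhere \cite[2.10.19]{Fed}. We can consequently find a compact subset $E$ of the closure of $E_0$, with $\nu(E)>0$, and a constant $K$ such that
\begin{equation}\label{e:dens}
\nu(Y)\le K(\diam Y)^\delta\qquad\text{for every set }Y\text{ that meets }E.
\end{equation}
Constants may now depend on $E_0$ and $E$. Fix an integer $q$ with $q\ell(c)>2t_0+4\ell(c)$, and set
\[
Y_m=\bigcup_{m\le k<2m}T^{qk}E.
\]
This union is disjoint, by Lemma~\ref{l:twist}(ii). Since $\|T^{qk}\|\le Cm$, it follows from \eqref{e:norm} and \eqref{e:conf} that
\begin{equation}\label{e:mass}
\nu(\ph Y_m)\ge m\,(Cm\|\ph\|)^{-\delta}.
\end{equation}

\begin{lemma}\label{l:miss}
For every $\eps'>0$ there exists $m$ such that $\ph Y_m$ is disjoint from $E$ whenever $|\ph c|\ge\eps'\|\ph\|$.
\end{lemma}

\begin{proof}
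Set $\gamma=\ph c$. Let $\lambda$ and $\lambda'$ belong to the union of the sets $\ph T^{qk}E_0$ with $k\ge m$. They have the same pattern relative to $\gamma$. By Lemma~\ref{l:twist}(i,ii), all their crossings with $\gamma$ have twisting at least $2m\ell(\gamma)-C\|\ph\|$. This is at least $m\ell(\gamma)$ if $m$ is large in terms of $\eps'$. All the crossing angles are then at most $\theta=2\e^{-m\ell(\gamma)/2}$.

Extend each piece, at each of its finite ends, by the ray of the lift of $\gamma$ that continues it with exterior angle at most $\theta$. Since all twistings are positive, the direction of this ray depends only on the side on which the piece lies. The end points at infinity of the extended piece thus depend only on its type. The extended piece has at most two corners, so it is within Hausdorff distance $C\theta$, in the projective tangent bundle, of the geodesic with the same end points.

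Comparing pieces of the same type shows that $\widehat\lambda$ lies within $C\theta$ of $\widehat\lambda'\cup\widehat\gamma$. By Lemma~\ref{l:twist}(iii), $\widehat\gamma$ lies within $C\e^{-(m-1)\ell(\gamma)/2}$ of $\widehat\lambda'$. By symmetry and by passing to the closure,
\[
\diam(\ph Y_m)\le\frac C{m\ell(\gamma)}\le\frac C{m\eps'\|\ph\|}.
\]
If $\ph Y_m$ met $E$, then \eqref{e:dens} and \eqref{e:mass} would give $m\le C(\eps')^{-\delta}$. It suffices to take $m$ larger than this.
\end{proof}

Let $\eps$ and $\cB_c$ be given by Lemma~\ref{l:bal} for $\alpha=c$. Fix $m$ as in Lemma~\ref{l:miss} for $\eps'=\eps/4$.

\begin{lemma}\label{l:mult}
The sets $\ph Y_m$ with $\ph\in\cB_c$ have bounded multiplicity.
\end{lemma}

\begin{proof}
Suppose that $\ph_1Y_m$ meets $\ph_2Y_m$, with $\|\ph_1\|\le\|\ph_2\|$. For some $k$ with $m\le k<2m$, the element $\psi=T^{-qk}\ph_1^{-1}\ph_2$ is such that $\psi Y_m$ meets $E$. By Lemma~\ref{l:miss}, $|\psi c|<\eps\|\psi\|/4$.

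Choose $\beta\in\{c,c'\}$ so that $\mu=\psi^{-1}\beta$ has $|\mu|\ge\|\psi\|/2$. Then
\[
i(\mu,c)=i(\beta,\psi c)\le|\psi c|,\qquad|\ph_2\mu|=|\ph_1T^{qk}\beta|\le Cm\|\ph_2\|.
\]
The inequality \eqref{e:bal} for $\ph_2$ now gives $\eps\|\psi\|/2\le\eps\|\psi\|/4+Cm$. So $\|\psi\|$ is bounded, and $\ph_1^{-1}\ph_2$ and its inverse belong to a fixed finite set.
\end{proof}

We can now conclude. Since $\nu$ is finite, Lemma~\ref{l:mult} and \eqref{e:mass} show that the series $\sum\|\ph\|^{-\delta}$ converges over $\cB_c$. By Lemma~\ref{l:bal}(i), it converges over $\Gamma$. This implies that $M(L)=o(L^\delta)$. By Proposition~\ref{p:cov}, $\cov(r)=o(r^\delta)$ and hence $\nu=0$. This contradiction proves Theorem~\ref{thm:meas}. \qed

\section{Non-orientable surfaces}\label{s:nonor}

We now suppose that $S$ is non-orientable. Theorem~\ref{thm:nonor} is the combination of Theorem~\ref{thm:growth} with Propositions~\ref{p:above} and \ref{p:below} below. Note that cutting $S$ along a curve preserves the Euler characteristic. It therefore lowers $D$ by $1$ if the curve is one-sided, and by $2$ if it is two-sided and non-separating.

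\begin{proposition}\label{p:above}
If $S=N_3$, then $\delta=2$. If $\chi(S)\le-2$, then $\delta>D-1$.
\end{proposition}

\begin{proof}
There is a non-separating curve $\alpha$ with orientable complement. Consider the multicurves $k\alpha+\mu$, where $\mu$ is an integral multicurve of the surface cut along $\alpha$, where $k=1$ if $\alpha$ is one-sided, and where $k\ge1$ is arbitrary otherwise. By \eqref{e:lattice}, at least $R^{D-1}/C$ of them have length at most $R$, once $R\ge C$. They are counted by $Z_1$. By Proposition~\ref{p:count}, $M(L)\ge L^{D-1}/C$ for large $L$, and $\delta\ge D-1$.

When $S=N_3$, the orbit $\Gamma c$ lies in the once-punctured torus $S_0$. Hence $s_c(L)\le CL^2$ and $\delta=2$.

When $\chi(S)\le-2$, take the images of the above multicurves under the elements $\ph\in\cB_\alpha$. A given multicurve arises from boundedly many $\ph$, by Lemma~\ref{l:bal}(ii), because $\ph\alpha$ is one of its components. With \eqref{e:norm}, this yields
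\[
Z_1(L)\ge\frac{L^{D-1}}C\sum_{\ph\in\cB_\alpha,\ \|\ph\|\le L/C}\|\ph\|^{-(D-1)}.
\]
The sum tends to infinity with $L$, by Lemma~\ref{l:bal}(i) and the lower bound on $M$. Since $Z_1(L)\le CL^\delta$ by Proposition~\ref{p:count} and \eqref{e:upper}, we must have $\delta>D-1$.
\end{proof}

For the upper bound, we count in two ways the multicurves without short one-sided components. Let $P(L,r)$ be the number of non-empty integral multicurves of length at most $L$ whose support contains no one-sided curve shorter than $r$.

\begin{lemma}\label{l:round}
For every large integer $r$ and every $L\ge r$,
\[
P(L,r)\le C(L/r)^DM(Cr).
\]
\end{lemma}

\begin{proof}
For an integral multicurve $\mu$, let $w_\mu$ assign to each word of length $2r+2$, considered up to reversal, the number of its occurrences along $\mu$, counted with weights. The function $w_\mu$ determines the number of arcs of $\mu$ joining any two sides of any triangle of $\Delta$, and hence determines $\mu$. The sum of its values is $\asymp\ell(\mu)$.

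Let $\mu$ be counted by $P(L,r)$, and let $G$ be the graph $G_r$ of its support. Let $W$ be the cone of non-negative weights on the edges of $G$ that satisfy the switch conditions, namely such that the sums on the two sides of each vertex agree. Then $w_\mu$ is an element of $W$ which is positive on every edge.

Conversely, an integer point $w\in W$ defines disjoint simple loops running along closed train paths. By Lemma~\ref{l:track}(iii), each of them is homotopic to a closed geodesic in the interior of $S$ with the same words. This geodesic is a curve, or a one-sided curve traversed twice. So $w=w_{\mu'}$ for some integral multicurve $\mu'$. Comparing the growth of the integer points of $W$ with \eqref{e:lattice} shows that $\dim W\le D$.

After erasing bivalent vertices there are finitely many possibilities for the switch conditions. Thus $W$ is generated by boundedly many integer vectors $v_j$ with bounded entries. Write $w_\mu=\sum x_jv_j$ with $x_j\ge0$, and set
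\[
q=\lceil L/r\rceil,\qquad w'=\sum\bigl(\lfloor x_j/q\rfloor+1\bigr)v_j.
\]
Then $0\le qw'-w_\mu\le Cq$ on each edge, and in particular $w'$ is positive on every edge. Since $G$ has at most $Cr$ edges, $w'=w_{\mu'}$ for a multicurve $\mu'$ of length at most $Cr$.

We claim that every one-sided curve $\alpha$ in the support of $\mu'$ has length at least $r/C$. This is true by hypothesis if $\alpha$ is in the support of $\mu$. Otherwise, a component of $\mu$ distinct from $\alpha$ shares a word of length $2r+2$ with $\alpha$. Lift $\alpha$ to the geodesic joining $0$ to $\infty$, whose stabilizer is generated by a map $a$ acting at infinity by $x\mapsto-\e^{\ell(\alpha)}x$. The component of $\mu$ has a lift with finite non-zero end points $x$, $y$ such that $\log|y/x|\ge r/C$. If $|y/x|>\e^{2\ell(\alpha)}$, this lift crosses its image under $a$ when $xy<0$, and its image under $a^2$ when $xy>0$. Since the component is simple, $2\ell(\alpha)\ge r/C$ as claimed.

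The one-sided components of $\mu'$ therefore have bounded weight. By Proposition~\ref{p:count}, there are at most $CM(Cr)$ possibilities for $\mu'$. Finally, $\mu'$ determines $w'$, hence the set of words labelling the edges of $G$, and hence $W$. The linear span of $W$ projects injectively to at most $D$ of the coordinates. So there are at most $(Cq)^D$ possibilities for $w_\mu$ once $\mu'$ is given.
\end{proof}

\begin{proposition}\label{p:below}
If $\chi(S)\le-2$, then $\delta<D$.
\end{proposition}

\begin{proof}
Fix a one-sided curve $\alpha$. By \eqref{e:lattice} for the surface cut along $\alpha$, at least $R^D/C$ integral multicurves of length at most $R$ have $\alpha$ as a component, once $R\ge C$. Let $\mu$ be one of them and let $\ph\in\cB_\alpha$. Each curve $\beta$ in the support of $\mu$ has $i(\beta,\alpha)=0$, so $\ell(\ph\beta)\ge\|\ph\|/C$ by \eqref{e:bal}. Also $\ell(\ph\mu)\le C\|\ph\|\ell(\mu)$. As before, a given multicurve $\ph\mu$ arises from boundedly many $\ph$. Hence
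\[
P(L,r)\ge\frac{L^D}C\sum_{\ph\in\cB_\alpha,\ Cr\le\|\ph\|\le L/C}\|\ph\|^{-D}.
\]
Compare with Lemma~\ref{l:round}, let $L$ tend to infinity, and use Lemma~\ref{l:bal}(i). We find that the series $\sum_{\ph\in\Gamma}\|\ph\|^{-D}$ converges and that, after enlarging the constant,
\begin{equation}\label{e:tail}
\sum_{\|\ph\|\ge r}\|\ph\|^{-D}\le Cr^{-D}M(Cr)\qquad\text{for every real }r\ge1.
\end{equation}

This inequality improves its own exponent. For $0<\eta<1$, consider the finite quantity
\[
I(R)=\sum_{\ph\in\Gamma}\|\ph\|^{-D}\min\{\|\ph\|,R\}^\eta.
\]
Multiply \eqref{e:tail} by $\eta r^{\eta-1}$ and integrate over $[1,R]$. Since $D\ge2$, this gives
\[
I(R)-I(1)\le C\eta\sum_{\|\ph\|\le CR}\int_{\|\ph\|/C}^\infty r^{\eta-1-D}\,dr\le C_2\,\eta\,I(R),
\]
where $C_2\ge1$ depends on neither $\eta$ nor $R$. For $\eta=1/(2C_2)$, it follows that $I(R)\le2I(1)$ for every $R$. The series $\sum\|\ph\|^{\eta-D}$ therefore converges, so that $M(L)\le CL^{D-\eta}$. By Proposition~\ref{p:cov}, $\delta\le D-\eta$.
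\end{proof}

\end{document}
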